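# Sobolev stochastic flows under Novikov's condition: the optimal size condition and applications to strong solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mohammed, Nilssen and Proske showed that $dX_t=b(t,X_t)\,dt+dB_t$ generates a flow of Sobolev homeomorphisms of $\mathbb R^d$ when $b$ is bounded and measurable. We determine how far boundedness can be relaxed. Given a Borel function $f\ge0$, every drift with $|b|\le f$ generates a flow whose derivative has weighted moments of all orders if and only if $\int_0^T f(t,\xi+B_t)^2dt$ has all exponential moments, where $\xi$ is a random initial point with a fixed density. The condition admits drifts beyond the critical Lebesgue and form-bounded classes.

As an application, we prove that for an arbitrary Borel drift every weak solution with $\int_0^T|b(t,X_t)|^2dt<\infty$ a.s. is strong, and that pathwise uniqueness holds among such solutions. In particular, a divergence-free drift in $L^2$ has a strong solution from almost every initial point.

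*Keywords:* singular drift, stochastic flows, Sobolev spaces, Novikov's condition, strong solutions.

## 1. Introduction

### An overview

Let $B$ be a Brownian motion in $\mathbb R^d$, $d\ge1$, and let $b:[0,T]\times\mathbb R^d\to\mathbb R^d$ be Borel. We study the equation
$$X_t=x+\int_s^t b(r,X_r)\,dr+B_t-B_s,\qquad s,t\in[0,T].\tag{1}$$
The main theorem of Mohammed, Nilssen and Proske [15] says that, for bounded $b$, its solutions form a flow of homeomorphisms lying in weighted spaces $W^{1,p}$ for every finite $p$. We extend that theorem in three ways.

- **A sufficient condition.** Boundedness can be replaced by Novikov's condition, averaged over the initial point. The resulting flow still solves (1) from every initial point.
- **Its necessity.** No weaker pointwise bound on $|b|$ guarantees the same conclusion for all $p$.
- **No condition on the drift.** For any Borel $b$, a solution along which $b$ is square integrable agrees, with probability arbitrarily close to one, with a trajectory of such a flow. It is therefore strong.

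### Background and statement of results

Let $\rho(x)=c_d\exp(-\sqrt{1+|x|^2})$, normalized to be a probability density. For a scalar or vector Borel function $b$, put
$$\mathcal N_\lambda(b)=\int_{\mathbb R^d}\mathbb E\exp\Big(\lambda\int_0^T|b(r,x+B_r)|^2dr\Big)\rho(x)\,dx .$$
Theorem 2 states that, if $p\ge4d+6$ is even and $\mathcal N_{36dp^2}(b)<\infty$, then (1) has a stochastic flow with
$$\phi_{s,t},\ \phi_{s,t}^{-1}\in L^p\big(\Omega;W^{1,p}(\mathbb R^d,\rho)\big)\qquad\text{for all }s,t.\tag{2}$$
Theorem 9 states that all drifts with $|b|\le f$ have flows satisfying (2) for all $p$ exactly when $\mathcal N_\lambda(f)<\infty$ for all $\lambda$. Theorem 12 is the result on arbitrary drifts.

Strong solvability for bounded drifts is due to Zvonkin [22] and Veretennikov [20]. Krylov and Röckner [10] treated $b\in L^q_tL^r_x$ with $d/r+2/q<1$, and flows in that range were studied in [5, 21]. The critical case was treated for diffuse initial data by Beck, Flandoli, Gubinelli and Maurelli [2], and for every initial point by Röckner and Zhao [16]. Krylov (see [9]) allows critical Morrey classes, and Kinzebulatov and Madou [8] allow small form bounds.

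The closest result on flows is that of Luo and Zhao [12, Theorem 1.2], who construct a Sobolev flow of homeomorphisms when the drift has a small form bound. Such drifts satisfy our hypothesis (Corollary 3), which also covers drifts that are not form-bounded on any open set (Remark 4). Unlike [9, 12], we consider only additive noise.

In the negative direction, Tsirelson [17] found a bounded path-dependent drift with no strong solution. Markovian examples were found by Hess-Childs and Rowan [7] and by Luo and Zhao [12]. Theorem 12 shows that in any Markovian example the integral $\int_0^T|b(t,X_t)|^2dt$ must be infinite with positive probability. Its closest antecedent is a preprint of Üstünel [18], which states strong existence under an integrability assumption on the Girsanov exponential. We do not use that result. Theorem 12 assumes neither a moment bound nor equivalence with Wiener measure.

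Our starting point is an energy estimate for the parabolic system satisfied by tensor moments of the Jacobian. That method comes from [2] and is also used in [12]. The new ingredient is a weight built from a Feynman–Kac solution, which removes the need for a form bound. Several other ideas are borrowed:

- the passage from gradient bounds to joint continuity follows [16];
- uniqueness rests on the principle of Cherny [3], expressed as invertibility of a shift as in [19];
- Section 3 uses forward and backward integrals in the manner of Lyons and Zheng [13];
- Lemma 13 is a space-time version of the approximation of smooth measures by Kato measures due to Albeverio and Ma [1].

Section 2 constructs the flow, Section 3 proves necessity, and Section 4 treats arbitrary drifts. The Appendix states the classical results (A1)–(A4) that we quote.

## 2. Existence of a Sobolev flow under Novikov's condition

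We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, and $\mathbb B_R=\mathbb B(0,R)$ for balls. The norm of $W^{1,p}(\mathbb R^d,\rho)$ is $(\int(|u|^p+|\nabla u|^p)\rho)^{1/p}$. Note that $|\nabla\rho|\le\rho$, so $\rho(x)\le e^{|x-y|}\rho(y)$.

On $C([0,T];\mathbb R^d)$, let $\mathbb W_\mu$ be Wiener measure with initial law $\mu$, and let $\mathbf W$ be Wiener measure with Lebesgue initial measure. The measure $\mathbf W$ is invariant under the reversal $\hat\omega_r=\omega_{T-r}$. Under the probability $\mathbf W^s=\rho(\omega_s)\mathbf W$, the point $\omega_s$ has density $\rho$ and is independent of the increments of $\omega$. We use the same symbols for the restrictions of these measures to paths on $[s,T]$, and square brackets for integrals. For $F\ge0$, the Cauchy–Schwarz inequality gives
$$\mathbf W^s[F]\le\mathbf W^u[F^2]^{1/2}\,\mathbf W^s\big[\rho(\omega_s)/\rho(\omega_u)\big]^{1/2}\le C_{d,T}\,\mathbf W^u[F^2]^{1/2}.\tag{3}$$

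The *energy* of a path is $A_b(\omega)=\int_0^T|b(r,\omega_r)|^2dr$. Thus $\mathcal N_\lambda(b)=\mathbf W^0[e^{\lambda A_b}]$. The Girsanov density on $[s,T]$ is
$$D^b_s=\exp\Big(\int_s^Tb(r,\omega_r)\cdot d\omega_r-\frac12\int_s^T|b(r,\omega_r)|^2dr\Big).$$
Throughout, $\xi$ has density $\rho$ and is independent of $B$.

**Definition 1.** A *stochastic flow* for (1) is a random field $\phi_{s,t}(x)$, $s,t\in[0,T]$, $x\in\mathbb R^d$, with the following properties.

1. Almost surely, $\phi$ is continuous in $(s,t,x)$, $\phi_{s,s}=\mathrm{id}$, and $\phi_{u,t}\circ\phi_{s,u}=\phi_{s,t}$ for all $s,u,t$.
2. The map $\phi_{s,t}$ is measurable for the completed $\sigma$-field generated by the increments of $B$ between $s$ and $t$.
3. For every $(s,x)$, almost surely, $\phi_{s,\cdot}(x)$ satisfies (1) with an absolutely convergent integral.
4. For every $s$ and almost every $x$, $A_b(\phi_{s,\cdot}(x))<\infty$ almost surely.

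By the first property, each $\phi_{s,t}$ is a homeomorphism with inverse $\phi_{t,s}$. The last property is automatic when $b$ is bounded.

**Theorem 2.** *Let $p\ge4d+6$ be an even integer, and suppose that $\mathcal N_{36dp^2}(b)<\infty$.*

*(a) Equation (1) has a stochastic flow with $\sup_{s,t}\mathbb E\|\phi_{s,t}\|^p_{W^{1,p}(\mathbb R^d,\rho)}<\infty$. Moreover,*
$$\mathbb E\int|\nabla\phi_{0,T}|^p\rho\,dx\le d^{p/2}e^T\mathcal N_{18dp^2}(b)^{1/4}.\tag{4}$$

*(b) Let $Y$ solve $dY=b(t,Y)dt+dB$ on $[s,T]$ and be adapted to a filtration for which $B$ is a Brownian motion. Suppose that $\int_u^T|b(r,Y_r)|^2dr<\infty$ a.s. for each $u>s$. Then a.s. $Y_t=\phi_{s,t}(Y_s)$ for all $t\ge s$. In particular, the flow is unique.*

*(c) If $b$ is bounded, then for all $s,t$ and almost every $x$,*
$$\mathbb E|\nabla\phi_{s,t}(x)|^p\le2^dd^{p/2}\exp\big(21dp^2\|b\|_\infty^2|t-s|\big).$$

Part (c) is included to recover the theorem of [15] with its general weights. For bounded $b$, it allows $\rho$ to be replaced by any $w$ with $\int(1+|x|^p)w<\infty$. By (b), the flows on bounded time intervals fit together into a flow on $\mathbb R$.

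**Corollary 3.** *Suppose that, for some $0\le g\in L^1(0,T)$ and almost every $t$,*
$$\|b(t,\cdot)\varphi\|_2^2\le\delta\|\nabla\varphi\|_2^2+g(t)\|\varphi\|_2^2,\qquad\varphi\in H^1(\mathbb R^d).\tag{5}$$
*Then $\mathcal N_\lambda(b)<\infty$ whenever $2\lambda\delta\le1$. Hence Theorem 2 applies if $\delta\le(72dp^2)^{-1}$.*

**Remark 4.** The hypothesis of Theorem 2 is strictly weaker than a small form bound. Let $r_k=e^{-k^3}$. For large $k$, choose cylinders $Q_k=[t_k,t_k+r_k^2]\times\mathbb B(x_k,r_k)$ so that every nonempty open subset of $[0,T]\times\mathbb R^d$ contains infinitely many of them. Put $f^2=\sum_kk\,r_k^{-2}1_{Q_k}$, which is finite almost everywhere.

The graph of $\omega$ meets $Q_k$ with $\mathbf W^0$-probability at most $Cr_k^d$, so it meets only finitely many cylinders. If $k$ is the largest index met, then $A_f\le k^2$. Therefore
$$\mathcal N_\lambda(f)\le1+C\sum_ke^{\lambda k^2-dk^3}<\infty\qquad\text{for all }\lambda.$$
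However, the scale-invariant quantities $r_k^{-d}\int_{Q_k}f^2$ tend to infinity. They would be bounded under (5), for any $\delta$, as one sees by testing with a cutoff function. They would also be bounded under any critical Lebesgue or Morrey condition that controls local $L^2$ norms.

We prove Theorem 2 in two steps. The first gives estimates for smooth drifts, and the second passes to the limit.

### Step 1: estimates for smooth drifts

In this step $b\in C_c^\infty([0,T]\times\mathbb R^d;\mathbb R^d)$, and $\phi$ is its classical flow. The following proposition is the main estimate of the paper.

**Proposition 5.** *Let $p\ge2$ be even and $s\le t$. Let $Z_r=Z_s+B_r-B_s$, where $Z_s$ is independent of $B$ and has either the density $\rho$ or a nondegenerate Gaussian density. Let $\sigma_r$ be the density of $Z_r$, and put*
$$U_0=17dp^2|b|^2+4p|b|\,|\nabla\log\sigma|.$$
*Then*
$$\int\big(\mathbb E|\nabla\phi_{s,t}(x)|^p\big)^2\sigma_s(x)\,dx\le d^p\Big(\mathbb E\exp\int_s^tU_0(r,Z_r)\,dr\Big)^{1/2}.$$

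*Proof.* **The moment system.** Let $\Xi=(\sum_ke_k\otimes e_k)^{\otimes p/2}\in(\mathbb R^d)^{\otimes p}$. Then $|\Xi|^2=d^{p/2}$, and $\langle\Xi,(J^\top)^{\otimes p}\Xi\rangle=|J|^p$ for every matrix $J$. Define
$$\Psi(r,x)=\mathbb E\big[(\nabla\phi_{r,t}(x)^\top)^{\otimes p}\big]\Xi .$$
It follows that
$$\big(\mathbb E|\nabla\phi_{s,t}(x)|^p\big)^2\le d^{p/2}|\Psi(s,x)|^2.\tag{6}$$

Let $L_j=\sum_{i=1}^p(e_jb^\top)^{(i)}$, where the superscript indicates action on the $i$th tensor factor. The Jacobian solves $\dot J=(\nabla b)J$, and $(\nabla b)^\top=\sum_j\partial_j(e_jb^\top)$. By the Feynman–Kac formula, $\Psi$ is smooth, has bounded derivatives, and solves
$$\partial_r\Psi+\tfrac12\Delta\Psi+b\cdot\nabla\Psi+\sum_j(\partial_jL_j)\Psi=0,\qquad\Psi(t,\cdot)=\Xi .$$
The triangle inequality over the $p$ factors gives
$$\Big(\sum_j|L_j\Psi|^2\Big)^{1/2}\le p\sqrt d\,|b||\Psi|,\qquad\Big(\sum_j|L_j^\top\Psi|^2\Big)^{1/2}\le p|b||\Psi|.$$

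**The weighted energy.** For a smooth, rapidly decaying weight $h(r,x)>0$, integration by parts yields
$$\begin{aligned}\frac d{dr}\int|\Psi|^2h={}&\int|\Psi|^2(\partial_r-\tfrac12\Delta)h+\int|\nabla\Psi|^2h-2\int\langle\Psi,b\cdot\nabla\Psi\rangle h\\&+2\sum_j\int\langle(L_j+L_j^\top)\Psi,\partial_j\Psi\rangle h+2\sum_j\int\langle L_j^\top\Psi,\Psi\rangle\partial_jh .\end{aligned}$$
Put $a=1+p+p\sqrt d\le\frac52p\sqrt d$. Since $|\nabla\Psi|^2-2a|b||\Psi||\nabla\Psi|\ge-a^2|b|^2|\Psi|^2$, we obtain
$$\frac d{dr}\int|\Psi|^2h\ge\int|\Psi|^2h\,\Big\{\frac{(\partial_r-\frac12\Delta)h}{h}-a^2|b|^2-2p|b||\nabla\log h|\Big\}.\tag{7}$$

**The choice of weight.** The function $U_0$ is continuous and compactly supported. Given $\varepsilon>0$, choose $U\in C_b^\infty$ with $U_0\le U\le U_0+\varepsilon$. Let $g$ solve $\partial_rg=\frac12\Delta g+Ug$ with $g_s=\sigma_s$, and take
$$h=\sqrt{\sigma g}.$$
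The Feynman–Kac formula shows that $g$ is comparable to $\sigma$. It also shows that the spatial derivatives of $g$ and $\sigma$ of order at most two are $O((1+|x|^2)\sigma)$. This justifies the integrations by parts above.

Set $z=\nabla\log h-\nabla\log\sigma=\frac12(\nabla\log g-\nabla\log\sigma)$. Since $\sigma$ solves the heat equation, direct differentiation gives
$$\frac{(\partial_r-\frac12\Delta)h}{h}=\frac U2+\frac{|z|^2}2 .$$
On the other hand,
$$2p|b||\nabla\log h|\le2p|b||\nabla\log\sigma|+2p^2|b|^2+\tfrac12|z|^2 .$$
Because $2(a^2+2p^2)\le17dp^2$, the expression in braces in (7) is nonnegative. Hence
$$\int|\Psi(s,\cdot)|^2\sigma_s\le|\Xi|^2\int h_t\le d^{p/2}\Big(\int g_t\Big)^{1/2}=d^{p/2}\Big(\mathbb E\exp\int_s^tU(r,Z_r)dr\Big)^{1/2}.$$
Combine this with (6) and let $\varepsilon\downarrow0$. ∎

From now on $p$ is as in Theorem 2. By (3),
$$K(b):=\sup_s\mathbf W^s\big[e^{18dp^2A_b}\big]\le C\mathcal N_{36dp^2}(b)^{1/2}.$$
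In the rest of the proof of Theorem 2, constants $C$ depend only on $d,p,T$ and an upper bound for $K$. Constants $C_R$ may also depend on $R$.

The field $\phi_{T-s,T-t}$ is the flow of the drift $-b(T-r,x)$ driven by $B_{T-r}-B_T$. This drift has the same value of $K$. It therefore suffices to prove our estimates for $s\le t$.

If $\sigma_s=\rho$, then $|\nabla\sigma_r|\le\sigma_r$, so $U_0\le18dp^2|b|^2+4$. Proposition 5 gives
$$\int\big(\mathbb E|\nabla\phi_{s,t}|^p\big)^2\rho\le d^pe^{2T}\,\mathbf W^s\big[e^{18dp^2A_b}\big]^{1/2}\le C.\tag{8}$$
Since $(D_s^b)^2\le(D_s^{4b})^{1/2}e^{3A_b}$, we also have
$$\mathbf W^s[(D_s^b)^2]\le\mathbf W^s[e^{6A_b}]^{1/2}\le C.\tag{9}$$
Girsanov's theorem now gives, for a functional $F\ge0$ of the path on $[s,T]$ and a function $f\ge0$ on $\mathbb R^d$,
$$\mathbb EF(\phi_{s,\cdot}(\xi))\le C\,\mathbf W^s[F^2]^{1/2},\qquad\mathbb Ef(\phi_{s,t}(\xi))\le C\|f\|_{L^2(\rho)}.\tag{10}$$
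The second inequality uses that the density of $\omega_t$ under $\mathbf W^s$ is at most $C\rho$.

**Lemma 6.** *(a) If $b'$ is another smooth compactly supported drift with the same bound on $K$, and $\phi'$ is its flow, then*
$$\sup_{s,t}\mathbb E|\phi_{s,t}(\xi)-\phi'_{s,t}(\xi)|\le C\,\mathbf W^0[A_{b-b'}^4]^{1/8}.$$

*(b) There is $\gamma=\gamma(d,p)>0$ such that $\mathbb E\|\phi\|^p_{C^\gamma([0,T]^2\times\mathbb B_R)}\le C_R$.*

*(c) For $s<t$, $|x|\le R$ and $f\in C_c^\infty(\mathbb R^d)$,*
$$|\mathbb Ef(\phi_{s,t}(x))|\le C_R(t-s)^{-1/2}\|f\|_{L^{4p}(\rho)}.\tag{11}$$

*Proof.* (a) For $0\le\theta\le1$, let $\phi^\theta$ be the flow of $b+\theta(b'-b)$. By convexity, these drifts satisfy the same bound on $K$. With $X_r=\phi^\theta_{s,r}(\xi)$, variation of constants gives
$$\partial_\theta X_t=\int_s^t\nabla\phi^\theta_{r,t}(X_r)\,(b'-b)(r,X_r)\,dr .$$
The map $\phi^\theta_{r,t}$ is independent of $X_r$. Applying (10) to $f(y)=\mathbb E|\nabla\phi^\theta_{r,t}(y)|^2$ and using (8), we find $\mathbb E|\nabla\phi^\theta_{r,t}(X_r)|^2\le C$. The Cauchy–Schwarz inequality and (10) then give
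$$\mathbb E|\partial_\theta X_t|\le C\,\mathbf W^s[A_{b-b'}^2]^{1/4}.$$
Integrate in $\theta$ and apply (3).

(b) Morrey's inequality on $\mathbb B(x,2|x-y|)$ and (8) give
$$\mathbb E|\phi_{s,t}(x)-\phi_{s,t}(y)|^p\le Ce^{|x|+2|x-y|}|x-y|^{p-d}.\tag{12}$$
For $t,t'\ge s$, (10) gives
$$\int_{\mathbb B_R}\mathbb E|\phi_{s,t}-\phi_{s,t'}|^pdx\le C_R|t-t'|^{p/2}.$$
For $s\le s'\le t$, write $\phi_{s,t}=\phi_{s',t}\circ\phi_{s,s'}$ and $\Delta_x=|\phi_{s,s'}(x)-x|$. Independence, (12) and (10) give
$$\int_{\mathbb B_R}\mathbb E|\phi_{s,t}-\phi_{s',t}|^pdx\le C_R\,\mathbb E\big[e^{2\Delta_\xi}\Delta_\xi^{p-d}\big]\le C_R|s-s'|^{(p-d)/2}.$$

Now let $s\le t$, $s'\le t'$ and $\ell=(|s-s'|+|t-t'|)^{1/2}$. Passing through the pair $(s\wedge s',t\vee t')$, we get
$$\int_{\mathbb B_R}\mathbb E|\phi_{s,t}-\phi_{s',t'}|^pdx\le C_R\ell^{p-d}.$$
Compare the value at $x$ with the average over $\mathbb B(x,\ell)$, using (12) and a larger $R$. This gives
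$$\mathbb E|\phi_{s,t}(x)-\phi_{s',t'}(x)|^p\le C_R\ell^{p-2d},\qquad|x|\le R.$$

The same estimates hold on the triangle $t\le s$, and the two triangles meet along the diagonal. Thus the $p$th moment of an increment of $\phi$ on $[0,T]^2\times\mathbb B_R$ is at most $C_R$ times the distance to the power $p/2-d$. Since $p/2-d>d+2$ and $\phi_{s,s}=\mathrm{id}$, Kolmogorov's criterion proves (b).

(c) Put $Pf(x)=\mathbb Ef(\phi_{s,t}(x))$ and $\tau=t-s$. By (A2),
$$|\nabla Pf|^2\le\frac{P(f^2)}{\tau}\cdot\frac1\tau\int_s^t\mathbb E|\nabla\phi_{s,r}|^2dr .$$
The inequalities of Jensen and Cauchy–Schwarz, together with (8) and (10), yield
$$\int|\nabla Pf|^p\rho\le C\tau^{-p/2}\Big(\int P(|f|^{2p})\rho\Big)^{1/2}\le C\tau^{-p/2}\|f\|^p_{L^{4p}(\rho)}.$$
Also $\|Pf\|_{L^p(\rho)}\le C\|f\|_{L^{4p}(\rho)}$ by (10). Since $p>d$, the Sobolev embedding on $\mathbb B_R$ gives (11). ∎

### Step 2: passage to the limit

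Let $b$ now satisfy the hypothesis of Theorem 2, and put $\lambda=36dp^2$.

**Lemma 7.** *There are drifts $b_n\in C_c^\infty$ with*
$$\|b_n\|_\infty\le\|b\|_\infty,\qquad\mathcal N_\lambda(b_n)\le\mathcal N_\lambda(b)+1,\qquad\mathbf W^0[A^4_{b_n-b}]\to0,$$
*whose flows $\phi^n$ converge almost surely, locally uniformly in $(s,t,x)$.*

*Proof.* The truncations $c_n=b1_{\{|b|\le n,\,|x|\le n\}}$ satisfy $\mathcal N_\lambda(c_n)\le\mathcal N_\lambda(b)$ and $\mathbf W^0[A_{c_n-b}]\to0$. The mollifications of $c_n$ are bounded by $n$ and converge to $c_n$ in $L^2$. Their energies therefore converge boundedly in probability.

A sufficiently fine mollification $b_n$ thus satisfies the first two requirements and $\mathbf W^0[A_{b_n-b}]\to0$. Since $A_{b_n-b}\le2A_{b_n}+2A_b$ has bounded moments of every order, the third requirement follows.

By Lemma 6(a), $(\phi^n)$ is Cauchy in $L^1(\Omega\times[0,T]^2\times\mathbb B_R)$. Lemma 6(b) and the inequality $\|u\|_\infty\le\varepsilon\|u\|_{C^\gamma}+C_{\varepsilon,R}\|u\|_{L^1}$ show that it is Cauchy in the expected supremum norm. Pass to a subsequence. ∎

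For a continuous path $\beta$, let $\Phi^n_{s,t}(x,\beta)$ solve (1) with $b_n,\beta$ in place of $b,B$. Let $\Phi_{s,t}(x,\beta)$ be its limit when the limit exists, and $x$ otherwise. This Borel map depends on $\beta$ only through its increments between $s$ and $t$. Set
$$\phi_{s,t}(x)=\Phi_{s,t}(x,B).$$
By Lemma 7, $\phi$ has the first two properties of Definition 1.

For a path $\omega$ of finite energy on $[s,T]$, define
$$(\Gamma^b_s\omega)_t=\omega_t-\omega_s-\int_s^tb(r,\omega_r)\,dr .$$
Put $\Gamma^b_s\omega=0$ for other paths.

**Lemma 8.** *Fix $s$. On $[s,T]$, the pair $(\phi_{s,\cdot}(\xi),B-B_s)$ has the law of $(\omega,\Gamma_s^b\omega)$ under $D_s^b\mathbf W^s$. Consequently, $\phi_{s,\cdot}(x)$ is a solution of finite energy on $[s,T]$ for almost every $x$. Moreover, for each $t\ge s$,*
$$\omega_t=\Phi_{s,t}(\omega_s,\Gamma^b_s\omega)\qquad\text{for $\mathbf W$-a.e. }\omega.\tag{13}$$

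*Proof.* For bounded continuous $F$, Girsanov's theorem gives
$$\mathbb EF(\phi^n_{s,\cdot}(\xi),B-B_s)=\mathbf W^s\big[D_s^{b_n}F(\omega,\Gamma_s^{b_n}\omega)\big].$$
We have $A_{b_n-b}\to0$ in $\mathbf W^s$-probability. Hence $D_s^{b_n}\to D_s^b$ and $\Gamma_s^{b_n}\omega\to\Gamma_s^b\omega$ in probability. The densities are uniformly integrable by (9), so we may pass to the limit. This proves the first assertion.

The second follows by Fubini's theorem. Identity (13) holds $D_s^b\mathbf W^s$-a.s. by the definition of $\phi$, and this measure is equivalent to $\mathbf W$. ∎

*Proof of Theorem 2.* Lemma 8 and its time reversal give the fourth property of Definition 1. We next prove the third, for which it again suffices to consider $t\ge s$.

Fix $(s,x)$ and put $X_t=\phi_{s,t}(x)$. Inequality (11) passes to the limit. Thus $X_u$ has a density for every $u>s$, and (11) extends to all Borel $f\ge0$. For $t\ge u$ we have $X_t=\phi_{u,t}(X_u)$, where $X_u$ is independent of the maps $\phi_{u,t}$. By Lemma 8, $X$ solves the equation on $[u,T]$.

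Consider
$$f_u(y)=\mathbb E\exp\int_u^T|b(r,\phi_{u,r}(y))|^2dr .$$
Lemma 8 and (9) give $\|f_u\|^{4p}_{L^{4p}(\rho)}\le C\,\mathbf W^u[e^{8pA_b}]^{1/2}\le C$. By Jensen's inequality and (11), with $R\ge|x|$,
$$\mathbb E\int_u^T|b(r,X_r)|^2dr\le\log\mathbb Ef_u(X_u)\le\log\big(C_R(u-s)^{-1/2}\big).$$
For $h_k=2^{-k}(T-s)$, $k\ge1$, it follows that
$$\mathbb E\int_{s+h_k}^{s+2h_k}|b(r,X_r)|\,dr\le\big(h_k\log(C_Rh_k^{-1/2})\big)^{1/2}.$$
These bounds are summable, so $\int_s^T|b(r,X_r)|dr<\infty$ a.s. Letting $u\downarrow s$ proves (1).

By (8) and (10), the maps $\phi^n_{s,t}$ are bounded in $L^p(\Omega;W^{1,p}(\mathbb R^d,\rho))$, uniformly in $n,s,t$. They therefore converge weakly to $\phi_{s,t}$ in that space, which gives the first bound in (a). Uniform integrability gives $\mathcal N_{\lambda/2}(b_n)\to\mathcal N_{\lambda/2}(b)$. Hence (4) follows from (8) with $s=0$.

For (b), let $s<u'<u\le t$. By (A1), the law of $Y$ on $[u',T]$ is absolutely continuous with respect to that of a Brownian motion started from $Y_{u'}$. Its law on $[u,T]$ is therefore absolutely continuous with respect to $\mathbf W$. Since $\Gamma_u^bY=B-B_u$, identity (13) gives $Y_t=\phi_{u,t}(Y_u)$ a.s. Let $u\downarrow s$ and use the joint continuity of $\phi$.

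For (c), first let $b$ be smooth and put $\tau=t-s>0$. Apply Proposition 5 with $Z_s\sim N(x,\varepsilon I)$. Then $|\nabla\log\sigma_r(Z_r)|$ has the law of $(\varepsilon+r-s)^{-1/2}|G|$, where $G$ is standard normal in $\mathbb R^d$. The measure $(\varepsilon+r-s)^{-1/2}dr$ on $[s,t]$ has mass at most $2\sqrt\tau$. Jensen's inequality, followed by $a|G|\le a^2+|G|^2/4$, gives
$$\mathbb E\exp\int_s^tU_0(r,Z_r)dr\le e^{17dp^2\|b\|_\infty^2\tau}\,\mathbb Ee^{8p\|b\|_\infty\sqrt\tau|G|}\le2^{d/2}e^{81dp^2\|b\|^2_\infty\tau}.$$
Letting $\varepsilon\downarrow0$ proves (c) for smooth drifts. The general case follows by weak lower semicontinuity, after integration against $\rho$ over arbitrary Borel sets. ∎

*Proof of Corollary 3.* Put $V=\lambda(|b|^2\wedge k)1_{\{|x|\le k\}}$ and
$$u(s,x)=\mathbb E\exp\int_s^TV(r,x+B_r-B_s)\,dr .$$
Then $\partial_su+\frac12\Delta u+Vu=0$, with $u-1$, $\partial_su$ and $\nabla^2u$ in $L^2$. With $\chi=\sqrt\rho$, condition (5) and $2\lambda\delta\le1$ give
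$$-\frac d{ds}\|u\chi\|_2^2=-\|\nabla(u\chi)\|_2^2+\|u\nabla\chi\|_2^2+2\int V(u\chi)^2\le\big(\tfrac14+2\lambda g(s)\big)\|u\chi\|_2^2 .$$
Hence $\int u(0,\cdot)\rho\le\exp(T/8+\lambda\|g\|_1)$. Let $k\to\infty$. ∎

## 3. Necessity of Novikov's condition

**Theorem 9.** *For a Borel function $f:[0,T]\times\mathbb R^d\to[0,\infty)$, the following are equivalent.*

*(i) $\mathcal N_\lambda(f)<\infty$ for every $\lambda>0$.*

*(ii) Every Borel drift with $|b|\le f$ has a stochastic flow satisfying (2) for every $p<\infty$.*

*Moreover, let $p\ge4d+6$ be even and put $q=p/d$. For any such $f$,*
$$\mathcal N_{q(q-1)}(f)\le\sup_{\substack{b\text{ bounded}\\|b|\le f}}\mathbb E\int|\nabla\phi_{0,T}|^p\rho\,dx\le d^{p/2}e^T\mathcal N_{18dp^2}(f)^{1/4}.\tag{14}$$

Thus the quadratic dependence on $p$ in Theorem 2 cannot be improved. We do not claim that the constants depending on $d$ are sharp.

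The proof compares the forward and backward Girsanov densities. If $b\in L^2_{\rm loc}([0,T]\times\mathbb R^d)$, then $A_b<\infty$ $\mathbf W$-a.e. We may therefore define the Itô integrals
$$M_b^+=\int_0^Tb(r,\omega_r)\cdot d\omega_r,\qquad M_b^-=-\int_0^Tb(T-r,\hat\omega_r)\cdot d\hat\omega_r .$$
They are linear in $b$, and $\|M_b^\pm\|_{L^2(\mathbf W)}=\|b\|_2$ for $b\in L^2$. For $q>1$, put
$$H_b=\exp\big(qM_b^-+(1-q)M_b^+-\tfrac12A_b\big),\qquad\Theta_q(b)=\mathbf W^0[H_b].$$
Convergence of drifts in $L^2_{\rm loc}$ implies convergence of $A_b$ and $M_b^\pm$ in $\mathbf W^0$-probability. By Fatou's lemma, $\Theta_q$ is lower semicontinuous on $L^2_{\rm loc}$.

**Lemma 10.** *Suppose that $b\in L^2_{\rm loc}$ has a stochastic flow with $\phi_{0,T}\in L^{qd}(\Omega;W^{1,qd}(\mathbb R^d,\rho))$. Then*
$$\Theta_q(b)\le\mathbb E\int|\nabla\phi_{0,T}|^{qd}\rho\,dx .$$

*Proof.* Put $D^\pm=\exp(M_b^\pm-\frac12A_b)$. By (A1), applied in both directions of time, the paths $\phi_{0,\cdot}(x)$ and $\phi_{T,\cdot}(x)$ have laws $D^+\mathbf W$ and $D^-\mathbf W$ under $dx\otimes\mathbb P$.

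For $F\ge0$, substitute $y=\phi_{0,T}(x)$ by means of (A3):
$$\mathbb E\big[F(\phi_{0,\cdot}(\xi))\,|\det\nabla\phi_{0,T}(\xi)|\big]=\mathbb E\int F(\phi_{T,\cdot}(y))\rho(\phi_{T,0}(y))\,dy=\mathbf W^0[FD^-].$$
Thus the conditional expectation of $|\det\nabla\phi_{0,T}(\xi)|$, given the trajectory $\phi_{0,\cdot}(\xi)$, is $D^-/D^+$ evaluated on that trajectory. Since $|\det J|\le|J|^d$, Jensen's inequality gives
$$\mathbb E|\nabla\phi_{0,T}(\xi)|^{qd}\ge\mathbf W^0\big[D^+(D^-/D^+)^q\big]=\Theta_q(b).\qquad∎$$

**Lemma 11.** *Let $g$ be a bounded Borel function with compact support, and let $c_N(t,x)=g(t,x)\sin(Nx_1)e_1$. For every measurable $F\ge0$,*
$$\liminf_{N\to\infty}\mathbf W^0[FH_{c_N}]\ge\mathbf W^0\big[Fe^{q(q-1)A_g}\big].$$

*Proof.* The occupation measure of the first coordinate $\omega^1$ is almost surely absolutely continuous. For such a path, the Riemann–Lebesgue lemma gives
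$$\int_0^Tk(r)e^{iN\omega^1_r}dr\to0\qquad\text{for every bounded measurable }k.\tag{15}$$
Consequently, almost surely,
$$A_{c_N}\to\tfrac12A_g,\qquad\sup_t\Big|\int_0^tc_N(r,\omega_r)dr\Big|\to0.\tag{16}$$
The convergence is uniform in $t$ because these primitives have a common Lipschitz constant.

We claim that $R_N=M^+_{c_N}+M^-_{c_N}$ tends to zero in probability. By the $L^2(\mathbf W)$ isometry, replacing $g$ by $g'$ changes $R_N$ by at most $C\|g-g'\|_2$ in $L^2(\mathbf W^0)$, uniformly in $N$. We may therefore assume that $g\in C_c^\infty$.

Then $R_N=2\int c_N\circ d\omega$ is a Stratonovich integral. Write
$$c_N=\nabla\psi_N+k_N,\qquad\psi_N=-N^{-1}g\cos(Nx_1),\qquad k_N=N^{-1}\cos(Nx_1)\nabla g .$$
The chain rule gives $\int\nabla\psi_N\circ d\omega=O(1/N)$. The Itô integral of $k_N$ tends to zero. Its Stratonovich correction is
$$-\frac12\int_0^T\sin(N\omega_r^1)\,\partial_1g(r,\omega_r)\,dr+O(1/N),$$
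which tends to zero by (15). This proves the claim.

Put $a=1-2q$ and $\mathcal E_N=D_0^{ac_N}$. These densities are bounded in $L^2(\mathbf W^0)$. Under $\mathcal E_N\mathbf W^0$, the path $\omega-a\int_0^\cdot c_N\,dr$ has law $\mathbf W^0$. By (16), $\mathbf W^0[\mathcal E_NG]\to\mathbf W^0[G]$ for every bounded Lipschitz functional $G$. Hence $\mathcal E_N\to1$ weakly in $L^2(\mathbf W^0)$.

Finally, $H_{c_N}=\mathcal E_NZ_N$, where
$$Z_N=\exp\big(qR_N+2q(q-1)A_{c_N}\big)\to Z:=e^{q(q-1)A_g}$$
in probability. For each $m$, the variables $(FZ_N)\wedge m$ converge strongly in $L^2$. Thus
$$\mathbf W^0[FH_{c_N}]\ge\mathbf W^0\big[\mathcal E_N\,((FZ_N)\wedge m)\big]\to\mathbf W^0[(FZ)\wedge m].$$
Let $m\to\infty$. ∎

*Proof of Theorem 9.* Theorem 2 shows that (i) implies (ii), and gives the upper bound in (14). For the lower bound, apply Lemmas 10 and 11 with $F=1$ and let $g$ increase to $f$.

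Suppose now that (i) fails. We first reduce to the case $f\in L^2_{\rm loc}$. If $f\notin L^2_{\rm loc}$, there is a point $z$ such that $f$ is not square integrable on any neighbourhood of $z$. The graph of $\omega$ is compact and almost surely misses $z$. Hence $z$ has neighbourhoods $O_k$ that the graph meets with $\mathbf W^0$-probability at most $8^{-k}$.

Choose $0\le g_k\le f1_{O_k}$ with $\mathbf W^0[A_{g_k}]=2^{-k}$. By Cauchy–Schwarz, $\mathbf W^0[A_{g_k}^2]\ge2^k$. The function $f'=\sup_{k\ge1}g_k\le f$ then satisfies $\mathbf W^0[A_{f'}]\le1$ and $\mathbf W^0[A_{f'}^2]=\infty$. It is locally square integrable and still violates (i), so we may replace $f$ by $f'$.

Assume therefore that $f\in L^2_{\rm loc}$ and $\mathcal N_\lambda(f)=\infty$. Choose $q>1$ with $q(q-1)\ge2\lambda$. The set $\mathcal X=\{b:|b|\le f\text{ a.e.}\}$ is complete in the metric of $L^2_{\rm loc}$. We show that $\Theta_q$ is unbounded on every nonempty open set $\mathcal O\subset\mathcal X$.

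Take $b_0\in\mathcal O$ and put $S=\{f\le k,\ |x|\le k\}$. For $k$ large, every element of $\mathcal X$ that agrees with $b_0$ on $S$ belongs to $\mathcal O$. Set $b_1=b_01_S$. If $0\le g\le f1_{S^c}$ is bounded and compactly supported, then $b_1+c_N\in\mathcal O$ and $H_{b_1+c_N}=H_{b_1}H_{c_N}$. Lemma 11, monotone convergence and Cauchy–Schwarz give
$$\sup_{\mathcal O}\Theta_q\ge e^{-2\lambda k^2T}\,\mathbf W^0\big[H_{b_1}e^{2\lambda A_f}\big]\ge e^{-2\lambda k^2T}\frac{\mathcal N_\lambda(f)^2}{\mathbf W^0[H_{b_1}^{-1}]}=\infty .$$
The denominator is finite because $b_1$ is bounded. Indeed, $M^+_{b_1}$ has all exponential moments under $\mathbf W^0$. The same holds for $M^-_{b_1}$ under $\mathbf W^T$, and hence under $\mathbf W^0$ by (3).

The closed sets $\{\Theta_q\le n\}$ thus have empty interior in $\mathcal X$. Baire's theorem provides a Borel drift with $|b|\le f$ and $\Theta_q(b)=\infty$. By Lemma 10, this drift violates (ii). ∎

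## 4. Application to equations with an arbitrary Borel drift

A *weak solution* is a pair $(X,B)$ on a filtered probability space, where $B$ is a Brownian motion for the filtration and $X$ is continuous, adapted, and satisfies $dX=b(t,X)dt+dB$ on $[0,T]$. It has *finite energy* if $A_b(X)<\infty$ almost surely. No moment of $A_b(X)$ is required.

**Theorem 12.** *Let $b:[0,T]\times\mathbb R^d\to\mathbb R^d$ be any Borel function, and let $\mu$ be any probability on $\mathbb R^d$. There are Borel sets $G_k\subset[0,T]\times\mathbb R^d$ with the following properties.*

*(a) $\mathcal N_\lambda(b1_{G_k})<\infty$ for all $\lambda$ and $k$. Thus $b1_{G_k}$ has a flow $\phi^k$ satisfying (2) for every $p<\infty$.*

*(b) Every weak solution of finite energy with initial law $\mu$ satisfies, almost surely,*
$$X=\phi^k_{0,\cdot}(X_0)\quad\text{on }[0,T]\quad\text{for all sufficiently large }k.$$

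*In particular, every weak solution of finite energy is adapted to the completed filtration of $(X_0,B)$. Two such solutions with the same initial value and the same Brownian motion coincide.*

The proof rests on a localization lemma. Write $\mathbb E_{t,x}$ for expectation when $\omega$ is a Brownian motion started from $x$ at time $t$. Extend $b$ by zero after time $T$, and put
$$\Omega_G=\{\omega:(t,\omega_t)\in G\text{ for a.e. }t\in[0,T]\}.$$

**Lemma 13.** *For every $\varepsilon>0$ there is a Borel set $G$ such that $\mathbb W_\mu(\{A_b<\infty\}\setminus\Omega_G)\le\varepsilon$ and*
$$\lim_{h\downarrow0}\ \sup_{t,x}\ \mathbb E_{t,x}\int_t^{t+h}(|b|^21_G)(r,\omega_r)\,dr=0.\tag{17}$$

*Proof.* We first make the expected energy bounded, and then make it uniformly small on short intervals.

Put $V=|b|^2$, $A_{t,T}=\int_t^TV(r,\omega_r)dr$ and $v(t,x)=\mathbb E_{t,x}e^{-A_{t,T}}$, with $e^{-\infty}=0$. The continuous martingale $m_t=\mathbb W_\mu[e^{-A_b}\mid\mathcal F_t]$ satisfies $m_t\le v(t,\omega_t)$ a.s. for each $t$. A nonnegative martingale stays at zero once it reaches zero. Hence $\inf_tm_t>0$ a.s. on $\{A_b<\infty\}$.

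By Fubini's theorem, for small $\eta>0$ the set $S_0=\{v\ge\eta\}$ satisfies
$$\mathbb W_\mu(\{A_b<\infty\}\setminus\Omega_{S_0})\le\varepsilon/2 .$$
Put $V_0=V1_{S_0}\le\eta^{-1}Vv$. For every $(t,x)$, the Markov property gives
$$\mathbb E_{t,x}\int_t^TV_0(r,\omega_r)dr\le\frac1\eta\,\mathbb E_{t,x}\int_t^TV(r,\omega_r)e^{-A_{r,T}}dr\le\frac1\eta.\tag{18}$$
For the last inequality, the integrand is the derivative of $r\mapsto e^{-A_{r,T}}$ on the interval where $A_{r,T}<\infty$, and vanishes elsewhere.

Next define
$$u_h(t,x)=\mathbb E_{t,x}\int_t^{t+h}V_0(r,\omega_r)dr,\qquad\zeta_h=\sup_t\int_t^{t+h}V_0(r,\omega_r)dr .$$
By (18) and dominated convergence, $\mathbb W_\mu[\zeta_h]\to0$ as $h\downarrow0$. For $j\ge1$, choose $h_j>0$ with $j\,\mathbb W_\mu[\zeta_{h_j}]\le\varepsilon2^{-j-1}$, and put $S_j=\{u_{h_j}\le1/j\}$.

For each $t$ we have $u_h(t,\omega_t)\le\mathbb W_\mu[\zeta_h\mid\mathcal F_t]$ a.s. Doob's inequality and Fubini's theorem give $\mathbb W_\mu(\Omega_{S_j}^c)\le\varepsilon2^{-j-1}$. Thus $G=\bigcap_{j\ge0}S_j$ satisfies the first assertion.

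To prove (17), fix $(t,x)$ and a compact set $S\subset G$. Let $\tau$ be the first time $r\ge t$ at which $(r,\omega_r)\in S$. On $\{\tau\le T\}$ we have $(\tau,\omega_\tau)\in S\subset S_j$. The strong Markov property gives
$$\mathbb E_{t,x}\int_t^{t+h_j}(V_01_S)(r,\omega_r)dr\le\mathbb E_{t,x}\big[1_{\{\tau\le T\}}u_{h_j}(\tau,\omega_\tau)\big]\le1/j .$$
As a function of $S$, the left side is a finite Borel measure by (18). Inner regularity allows us to replace $S$ by $G$. Since $V_01_G=V1_G$, this proves (17). ∎

*Proof of Theorem 12.* Let $G_k$ be given by Lemma 13 with $\varepsilon=2^{-k}$, and put $b^k=b1_{G_k}$. By (A4),
$$\sup_x\mathbb E_{0,x}e^{\lambda A_{b^k}}<\infty\qquad\text{for all }\lambda .$$
This proves (a). Let $\Phi^k$ be the solution map constructed in Section 2 for $b^k$.

By Novikov's criterion, $D_0^{b^k}\mathbb W_\mu$ is a probability equivalent to $\mathbb W_\mu$. Under it, $(\omega,\Gamma_0^{b^k}\omega)$ is a weak solution of finite energy for the drift $b^k$. Theorem 2(b) gives, for each $t$,
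$$\omega_t=\Phi^k_{0,t}(\omega_0,\Gamma_0^{b^k}\omega)\qquad\mathbb W_\mu\text{-a.s.}\tag{19}$$
By the Borel–Cantelli lemma, $\mathbb W_\mu$-almost every path with $A_b<\infty$ belongs to $\Omega_{G_k}$ for all large $k$.

Let $(X,B)$ be a weak solution of finite energy for $b$ with initial law $\mu$. By (A1), the law of $X$ is absolutely continuous with respect to $\mathbb W_\mu$. Hence (19) holds almost surely with $X$ in place of $\omega$, and almost surely $X\in\Omega_{G_k}$ for all large $k$. For those $k$,
$$\Gamma_0^{b^k}X=\Gamma_0^bX=B .$$
So (19) reads $X_t=\phi^k_{0,t}(X_0)$. Continuity extends this from rational $t$ to all $t$.

The last assertions follow because $X_t=\lim_k\Phi^k_{0,t}(X_0,B)$, and the maps $\Phi^k$ depend only on $b$ and $\mu$. ∎

**Corollary 14.** *Let $b\in L^2([0,T]\times\mathbb R^d)$ have distributional divergence zero. For almost every $x$, equation (1) with $s=0$ has a strong solution $X^x$ of finite energy, pathwise unique in that class. There is a jointly measurable version such that, for each $t$, almost surely, $x\mapsto X_t^x$ is injective outside a null set and approximately differentiable almost everywhere.*

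For Leray solutions of the Navier–Stokes equations, uniqueness from almost every point was proved by Galeati [6]. Corollary 14 requires no Sobolev regularity of $b$.

*Proof.* Let $b_n$ be space-time mollifications of $b$. They are divergence-free, so their flows preserve Lebesgue measure. If $X^n$ is the solution with drift $b_n$ started from $\xi$, then
$$\mathbf W^0\big[D_0^{b_n}\log D_0^{b_n}\big]=\tfrac12\mathbb EA_{b_n}(X^n)\le\tfrac12\|\rho\|_\infty\|b\|_2^2 .$$
The densities are therefore uniformly integrable. They converge in probability to $D_0^b$, so $\mathbf W^0[D_0^b]=1$. Girsanov's theorem gives a weak solution of finite energy with initial density $\rho$.

Apply Theorem 12 with $\mu=\rho\,dx$. For $dx\otimes\mathbb P$-almost every point, the paths $\phi^k_{0,\cdot}(x)$ are eventually independent of $k$, and their limit $X^x$ solves (1) with finite energy. Uniqueness follows from Theorem 12 with $\mu=\delta_x$.

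Almost surely, the sets
$$E_k=\{x:X^x=\phi^j_{0,\cdot}(x)\text{ for all }j\ge k\}$$
increase to a set of full measure. On $E_k$, the map $x\mapsto X_t^x$ agrees with a homeomorphism in $W^{1,p}_{\rm loc}$, $p>d$, which is differentiable almost everywhere. This gives injectivity on $\bigcup_kE_k$, and approximate differentiability at almost every density point of each $E_k$. ∎

**Remark 15.** (i) For $d\ge2$, the exponent $2$ in the energy cannot be lowered. Luo and Zhao [12] construct a drift $t^{-1/2}v(x/\sqrt t)$, with $v$ bounded, for which the equation started from the origin has a weak solution but no strong one. Along every path, this drift belongs to $L^q(dt)$ for all $q<2$.

(ii) Uniqueness in Theorem 12 does not extend to solutions of infinite energy. Take $d=1$ and $b(t,x)=t^{-2/3}1_{\{x>t^{1/3}\}}$ for $t>0$. Both $B_t$ and $3t^{1/3}+B_t$ solve the equation from $0$ up to a positive stopping time. Both can be continued to $[0,T]$, since $b$ is bounded on $\{t\ge\varepsilon\}$ for each $\varepsilon>0$. Only the first has finite energy. We do not know whether the energy restriction can be dropped in Theorem 2(b).

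## Appendix

The following classical results were used above.

**(A1) Absolute continuity** [11, Chapter 7]. Let $dY=b(t,Y)dt+dB$ on $[s,T]$, where $Y$ is adapted to a filtration for which $B$ is a Brownian motion. Suppose that $\int_s^T|b(r,Y_r)|^2dr<\infty$ a.s. Then the law of $Y$ is absolutely continuous with respect to the law of $Y_s+B-B_s$. If the energy is also a.s. finite under the latter law, the density is $D_s^b$.

**(A2) The Bismut–Elworthy–Li formula** [4]. For $b\in C_c^\infty$, $f\in C_b^1$ and $s<t$,
$$\nabla_x\mathbb Ef(\phi_{s,t}(x))=\frac1{t-s}\,\mathbb E\Big[f(\phi_{s,t}(x))\int_s^t\nabla\phi_{s,r}(x)^\top dB_r\Big].$$

**(A3) Change of variables** [14]. If $\psi$ is a homeomorphism of $\mathbb R^d$ in $W^{1,p}_{\rm loc}$ with $p>d$, then $\int(F\circ\psi)|\det\nabla\psi|\,dx=\int F\,dy$ for every Borel $F\ge0$.

**(A4) Khasminskii's lemma.** If $V\ge0$ is Borel and $\sup_{t,x}\mathbb E_{t,x}\int_t^{t+h}V(r,\omega_r)dr\le\alpha<1$, then
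$$\sup_x\mathbb E_{0,x}\exp\int_0^TV(r,\omega_r)dr\le(1-\alpha)^{-\lceil T/h\rceil}.$$
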